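\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{pgr}[thm]{}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\DeclareMathOperator{\topdim}{topdim}
\DeclareMathOperator{\locdim}{locdim}
\DeclareMathOperator{\dr}{dr}
\DeclareMathOperator{\rr}{rr}
\newcommand{\nd}{\dim_{\mathrm{nuc}}}

\begin{document}

\title{The nuclear dimension of type I $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46L05, 46L85; Secondary 54F45}

\begin{abstract}
We show that the nuclear dimension of every type I $C^*$-algebra equals its topological dimension. The decomposition rank has the same value if all irreducible representations are quasidiagonal, and is infinite otherwise.

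More generally, the nuclear dimension of an extension is the maximum of the values for the ideal and the quotient whenever the quotient is of type I or the ideal has real rank zero. We also show that the real rank never exceeds the nuclear dimension and, using a uniqueness theorem of Evington, Faurot and Schafhauser, that all graph $C^*$-algebras have nuclear dimension at most one.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
The spectrum of a type I $C^*$-algebra is built from locally compact Hausdorff pieces. Brown and Pedersen, \cite{BP09}, defined the topological dimension as the supremum of the dimensions of these pieces. Thiel, \cite{Thi13}, proved that this invariant is a noncommutative dimension theory on type I algebras: it obeys six permanence axioms that also hold for the decomposition rank, \cite{KW04}, and the nuclear dimension, \cite{WZ10}. He left open how it is related to these two theories.

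We determine the relation completely. For every type I $C^*$-algebra $A$, separable or not, Theorem~\ref{thm:main} gives
\begin{align*}
\nd(A)&=\topdim(A),\\
\dr(A)&=\begin{cases}\topdim(A)&\text{if all irreducible representations are quasidiagonal,}\\ \infty&\text{otherwise.}\end{cases}
\end{align*}
Thiel's theorem is an immediate consequence of the first formula.

That formula was known for separable continuous trace algebras, \cite{KW04,WZ10}, and for separable subhomogeneous algebras, \cite{Win04}. Brake and Winter proved it for the Toeplitz algebra, \cite{BW19}, and Gardner and Tikuisis for extensions of $C(X)$ by the compact operators, \cite{GT22}.

The difficulty lies in extensions. The general estimate $\nd(A)\leq\nd(I)+\nd(A/I)+1$ of \cite[Proposition 2.9]{WZ10} gives no bound along an infinite composition series. Problem LXXXII of \cite{STW} asks whether
\begin{equation}\label{eq:max}
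\nd(A)=\max\{\nd(I),\nd(A/I)\}.
\end{equation}
This is known for quasidiagonal extensions, \cite{RST15}, and for several classes of extensions by AF or Kirchberg ideals, see \cite{Evi22,ENSW} and the references there. Most recently, Evington, Faurot and Schafhauser, \cite{EFS26}, treated full, separable extensions with stable ideal. They bound $\nd(A)$ by the maximum of $\nd(I)+1$ and a faithful variant of $\nd(A/I)$, and they remove the $+1$ for Kirchberg ideals. One of the smallest cases they leave open is of type I, namely an extension of $C(\mathbb T)$ by $C(\mathbb T)\otimes\mathbb K$.

In Section~\ref{sec:charts} we study a single colour of an approximation, which we call a chart. A first application is the inequality $\rr(A)\leq\nd(A)$ for all $C^*$-algebras, see Theorem~\ref{thm:rr}.

In Section~\ref{sec:ext} we glue each colour of the quotient to a colour of the ideal. This yields $\nd(A)\leq\max\{\nd(I),\dr(A/I)\}$ for every extension, and it proves \eqref{eq:max} when $I$ has real rank zero. The idea of reusing colours, and of applying Lin's theorem on almost commuting matrices to do so, goes back to \cite{BW19}. Our way of merging pieces is modelled on the saturated unions used for asymptotic dimension in \cite{BD01}.

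In Section~\ref{sec:typeI} we prove the main theorem, and we obtain \eqref{eq:max} for every type I quotient. For type I algebras we also improve Thiel's estimate $\rr(A)\leq\topdim(A)+2$ to the optimal $\rr(A)\leq\topdim(A)$.

In Section~\ref{sec:graph} we show that graph $C^*$-algebras have nuclear dimension at most one. This answers Problem LXXXIII of \cite{STW}; the previous bound was two, \cite{EFS26}. Only that section depends on the preprint \cite{EFS26}. We do not settle \eqref{eq:max} for arbitrary extensions, see Remark~\ref{rmk:open}.

\section{Preliminaries}

\noindent
Ideals are closed and two-sided, and $Q\colon A\to A/I$ denotes the quotient map. We write $A^+$ for the algebra obtained by adjoining a new unit, and $x=_\varepsilon y$ if $\|x-y\|\leq\varepsilon$. Completely positive (contractive) is abbreviated c.p.\ (c.p.c.). General references are \cite{Bla06,Ped79}.

\begin{pgr}\label{pgr:oz}
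Let $\varphi\colon B\to D$ be a c.p.c.\ order zero map with $B$ unital, and set $k=\varphi(1)$. By \cite{WZ09}, $\varphi(x)=k\rho(x)$ for a ${}^*$-homomorphism $\rho\colon B\to D^{**}$ commuting with $k$. We take $\rho(x)$ to be the strong limit of $(k+1/m)^{-1}\varphi(x)$. Thus $\varphi(x)\varphi(y)=k\varphi(xy)$, and whatever commutes with $\varphi(B)$ commutes with $\rho(B)$. For continuous $f\colon[0,1]\to[0,1]$ with $f(0)=0$, the map $f(\varphi):=f(k)\rho$ is a c.p.c.\ order zero map into $C^*(\varphi(B))$.

If $B$ is finite-dimensional, then c.p.c.\ order zero maps from $B$ into a quotient lift to c.p.c.\ order zero maps, see \cite[2.4]{KW04}.
\end{pgr}

\begin{pgr}\label{pgr:dim}
An \emph{$(n+1)$-coloured approximation} for a finite set $S\subset A$ within $\varepsilon$ consists of finite-dimensional $C^*$-algebras $F_0,\dots,F_n$, c.p.c.\ maps $\psi_i\colon A\to F_i$ and c.p.c.\ order zero maps $\varphi_i\colon F_i\to A$, such that $\sum_i\varphi_i\psi_i(a)=_\varepsilon a$ for $a\in S$. One has $\nd(A)\leq n$ if these exist for all $S$ and $\varepsilon$, and $\dr(A)\leq n$ if one can also arrange $\|\sum_i\varphi_i(1)\|\leq1$.

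Both invariants satisfy the following axioms, see \cite{KW04,WZ10} and \cite[Section 3]{Thi13}. They do not increase when passing to ideals (D1) or quotients (D2). They take the maximum on direct sums (D3) and are unchanged by unitization (D4). An upper bound passes from an approximating family of subalgebras to the whole algebra (D5). Every separable subalgebra of $A$ lies in a separable subalgebra whose dimension is at most that of $A$ (D6).

Nuclear dimension is also Morita-invariant and does not increase on hereditary subalgebras, \cite[2.5, 2.8]{WZ10}.
\end{pgr}

\begin{pgr}\label{pgr:topdim}
For $A$ of type I, $\topdim(A)$ is the supremum of the local covering dimensions $\locdim(Y)$ of the locally closed Hausdorff subsets $Y$ of the spectrum. Such an algebra has a composition series $(J_\alpha)_{\alpha\leq\mu}$, with $J_0=0$, whose successive quotients have continuous trace. If $X_\alpha$ is the spectrum of $J_{\alpha+1}/J_\alpha$, then $\topdim(A)=\sup_\alpha\locdim(X_\alpha)$ by \cite[Proposition 2.6]{BP09}.
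\end{pgr}

\begin{pgr}\label{pgr:qd}
A representation $\pi$ of $A$ is \emph{quasidiagonal} if there is a net of finite-rank projections $q_\nu$, converging strongly to $1$, with $\|[q_\nu,\pi(a)]\|\to0$ for all $a\in A$. If $\dr(A)<\infty$, then all representations of $A$ are quasidiagonal. This is \cite[Theorem 5.3]{KW04} for separable $A$, and the general case follows by (D6).
\end{pgr}

\begin{pgr}\label{pgr:lin}
Given $A$, let $\Lambda$ be the directed set of pairs $(S,\varepsilon)$ with $S\subset A$ finite and $\varepsilon>0$. Fix an ultrafilter $\omega$ on $\Lambda$ that contains all tails. We write $\prod_\omega$ for ultraproducts, and $A\subset A_\omega$ for the ultrapower. For separable $A$, we can use a free ultrafilter on $\Lambda=\mathbb N$ instead.

Let $G=\prod_\omega G_\lambda$ with all $G_\lambda$ finite-dimensional. Lin's theorem, \cite{Lin97}, says that almost commuting self-adjoint contractive matrices are close to commuting self-adjoint matrices, uniformly in the matrix size. Hence commuting self-adjoint elements $x,s\in G$ have commuting self-adjoint representatives. Taking spectral projections, we get for each $\gamma\in\mathbb R$ a projection $p\in G$, commuting with $x$ and $s$, such that
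\[
p(x-\gamma)\geq0\geq(1-p)(x-\gamma).
\]
\end{pgr}

\begin{pgr}\label{pgr:rn}
Let $A$ be unital and let $u\in A_\omega\cap A'$ be a positive contraction. Suppose that c.p.\ maps $\Phi_j\colon A\to A_\omega$ satisfy $\sum_j\Phi_j(a)=ua$ for all $a\in A$. Then each $\Phi_j$ is dominated, in the c.p.\ order, by the inclusion $A\to A_\omega$. A unital representation is its own minimal Stinespring dilation. So Arveson's Radon--Nikodym theorem, \cite[Theorem 1.4.2]{Arv69}, gives $\Phi_j(a)=\Phi_j(1)a=a\Phi_j(1)$.
\end{pgr}

\section{Charts for $C^*$-algebras}\label{sec:charts}

\noindent
In this section we pass to the ultrapower, where each colour of an approximation satisfies exact relations. The main tool is Lemma~\ref{lma:cut}, which cuts a colour along a given order zero map. Until Theorem~\ref{thm:rr}, $A$ is unital and $J$ is an ideal of $A$.

\begin{dfn}
A \emph{chart in $J$} is a triple $(G,\sigma,\theta)$ with the following properties:
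\begin{enumerate}[(i)]
\item $G=\prod_\omega G_\lambda$ with all $G_\lambda$ finite-dimensional;
\item $\sigma\colon A\to G$ is induced by c.p.c.\ maps $\sigma_\lambda\colon A\to G_\lambda$;
\item $\theta\colon G\to J_\omega$ is induced by c.p.c.\ order zero maps $\theta_\lambda\colon G_\lambda\to J$;
\item the element $u:=\theta\sigma(1)$ satisfies $\theta\sigma(a)=ua=au$ for all $a\in A$.
\end{enumerate}
We call $u$ the \emph{weight} and always write $s:=\sigma(1)$. The chart is \emph{flat} if $u=\theta(1)$.
\end{dfn}

\begin{lma}\label{lma:chart}
Let $(G,\sigma,\theta)$ be a chart in $J$ with weight $u$.
\begin{enumerate}[(1)]
\item For $a\in A$ and $x\in G$ we have $a\theta(sx)=\theta(\sigma(a)x)$ and $\theta(xs)a=\theta(x\sigma(a))$.
\item If $\theta$ is injective, then $\sigma$ has order zero. If the chart is also flat, then $s=1$.
\item For $\eta>0$ there is a chart $(G',\sigma',\theta')$ in $J$, with $\theta'$ injective, whose weight satisfies $0\leq u-u'\leq\eta$. It is flat if the given chart is.
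\end{enumerate}
\end{lma}
\begin{proof}
(1) We have $\theta(\sigma(a)x)\theta(1)=\theta\sigma(a)\theta(x)=a\theta(s)\theta(x)=a\theta(sx)\theta(1)$. The support projection of $\theta(1)$ acts as a unit on $\theta(G)$, so we may cancel $\theta(1)$. The second formula follows by taking adjoints.

(2) We have $\theta(1)\theta(\sigma(a)\sigma(b))=u^2ab=\theta(1)\theta(s\sigma(ab))$. Thus $\sigma(a)\sigma(b)=s\sigma(ab)$, and $\sigma$ preserves orthogonality. Flatness means $\theta(s)=\theta(1)$.

(3) Let $z_\lambda$ be the sum of the minimal central projections $e\in G_\lambda$ with $\|\theta_\lambda(e)\|>\eta$, and set $z=(z_\lambda)$. Then $\|\theta(x)\|\geq\eta\|x\|$ on $zG$, and $\|\theta(1-z)\|\leq\eta$. By (1), $(zG,z\sigma,\theta|_{zG})$ is a chart with weight $\theta(sz)$. In the flat case, $\theta(sz)\theta(1)=\theta(s)\theta(z)=\theta(z)\theta(1)$, and so $\theta(sz)=\theta(z)$.
\end{proof}

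\noindent
To treat the decomposition rank by induction over ideals, we need a relative version of it.

\begin{dfn}\label{dfn:rel}
We write $\dr(J,A)\leq n$ if for every finite $S\subset A$ and $\varepsilon>0$ there are finite-dimensional $F_0,\dots,F_n$, c.p.c.\ maps $\psi_i\colon A\to F_i$ and c.p.c.\ order zero maps $\varphi_i\colon F_i\to J$ such that, with $k_i=\varphi_i(1)$ and $k=\sum_ik_i$:
\begin{enumerate}[(i)]
\item $\varphi_i\psi_i(a)=_\varepsilon ak_i$ for all $a\in S$ and all $i$;
\item $\|k\|\leq1$, and $kb=_\varepsilon b$ for all $b\in S\cap J$.
\end{enumerate}
\end{dfn}

\noindent
It suffices to consider sets $S$ of self-adjoint contractions. Clearly $\dr(J,A)\leq n$ implies $\dr(J)\leq n$. We say that charts in $J$ \emph{cover} $J$ if the sum $u$ of their weights is a contraction with $ub=b$ for all $b\in J$.

\begin{lma}\label{lma:cover}
\begin{enumerate}[(1)]
\item If $\nd(J)\leq n$, then $J$ is covered by $n+1$ charts. If $J$ also has real rank zero, then the maps $\theta_\lambda$ of these charts can be taken to be inclusions of subalgebras.
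\item If $\dr(J,A)\leq n$, then $J$ is covered by $n+1$ flat charts.
\item If $\dr(A)\leq n$, then $\dr(A,A)\leq n$.
\end{enumerate}
\end{lma}
\begin{proof}
(1) For $\lambda=(S,\varepsilon)$, choose $h_\lambda$ in a quasicentral approximate unit of $J$ such that $h_\lambda^{1/2}ah_\lambda^{1/2}=_\varepsilon h_\lambda a=_\varepsilon ah_\lambda$ for $a\in S$, and $h_\lambda b=_\varepsilon b$ for $b\in S\cap J$. Choose an $(n+1)$-coloured approximation $(G_{j,\lambda},\psi_{j,\lambda},\theta_{j,\lambda})_j$ of $J$ for $h_\lambda^{1/2}Sh_\lambda^{1/2}$ within $\varepsilon$. Set $\sigma_{j,\lambda}(a)=\psi_{j,\lambda}(h_\lambda^{1/2}ah_\lambda^{1/2})$ and $u=(h_\lambda)$. Then $\sum_j\theta_j\sigma_j(a)=ua=au$, and \ref{pgr:rn} shows that we have charts.

Suppose $J$ has real rank zero. On each matrix summand, $\theta_{j,\lambda}$ has the form $x\mapsto x\otimes d$, where $d=\theta_{j,\lambda}(e_{11})$. Approximate $d$ by a positive contraction with finite spectrum in $\overline{dJd}$, as in \cite[Lemma 2.4]{Win05}. This approximates $\theta_{j,\lambda}$ within $\varepsilon$ by a c.p.c.\ map into a finite-dimensional subalgebra of $J$. Use that subalgebra as the new $G_{j,\lambda}$, and compose $\sigma_{j,\lambda}$ with this map.

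(2) For each $\lambda$, use the maps of Definition~\ref{dfn:rel}.

(3) The construction in (1), with $h_\lambda=1$ and contractive approximations, gives $\sum_j\theta_j(1)\leq1=\sum_j\theta_j\sigma_j(1)$. Hence all the charts are flat, and a suitable $\lambda$ provides the required maps.
\end{proof}

\begin{lma}\label{lma:cut}
Let $(G,\sigma,\theta)$ be a chart with $\theta$ injective. Let $\varphi\colon F\to A$ be c.p.c.\ order zero, with $F$ finite-dimensional, and set $k=\varphi(1)$. Let $0<\eta<1$ and $g(t)=\min\{1,t/\eta^2\}$. Then there are orthogonal projections $p,r\in G$, commuting with $s$, such that:
\begin{enumerate}[(a)]
\item $sp\geq\eta^2p$, $sr\geq\eta r$ and $\|s(1-p-r)\|\leq\eta$;
\item $p$ commutes with $\sigma(b)$ for all $b\in C^*(\varphi(F))$;
\item $\sigma(ag(k))p=\sigma(a)p$ for all $a\in A$;
\item $(k-\eta)_+\theta(r)=0$.
\end{enumerate}
\end{lma}
\begin{proof}
By Lemma~\ref{lma:chart} and \ref{pgr:oz}, $\sigma=s\pi(\cdot)$ for a ${}^*$-homomorphism $\pi\colon A\to G^{**}$ commuting with $s$. The map $\tau=\sigma\varphi$ has order zero, so $\tau=d\rho(\cdot)$ with $d=\tau(1)=s\pi(k)$ and $\rho\colon F\to G^{**}$. The element $s$ commutes with $\tau(F)$ and $\rho(F)$.

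Let $e^l_{ij}$ be matrix units for $F$, and set $x_l=\tau(e^l_{11})$. By \ref{pgr:lin}, there are projections $p_l\in G$, commuting with $x_l$ and $s$, such that $x_lp_l\geq\eta^2p_l$ and $x_l(1-p_l)\leq\eta^2$. In particular $p_l\leq\rho(e^l_{11})$. Define
\[
p=\sum_{l,i}\rho(e^l_{i1})\,p_l\,\rho(e^l_{1i}).
\]
This projection lies in $G$, since $\rho(e^l_{i1})p_l=\tau(e^l_{i1})(x_lp_l)^{-1}$ with the inverse taken in $p_lGp_l$. It commutes with $\rho(F)$, $s$ and $d$, and
\[
dp\geq\eta^2p,\qquad d(1-p)\leq\eta^2 .
\]
As $p$ commutes with $s$ and $\tau(F)$, it commutes with $\pi(\varphi(F))$. This gives (b). Since $s\geq d$ and $\pi(k)\geq d$, we get $sp\geq\eta^2p$ and $\pi(k)p\geq\eta^2p$. So $\pi(g(k))p=p$, which gives (c).

The corner $(1-p)G(1-p)$ is again an ultraproduct of finite-dimensional algebras. Applying \ref{pgr:lin} there to $s(1-p)$, with $\gamma=\eta$, yields a projection $r\leq1-p$ that commutes with $s$ and satisfies (a).

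Now $r$ is dominated by the spectral projections $1_{[0,\eta^2]}(s\pi(k))$ and $1_{[\eta,1]}(s)$. Since $s$ and $\pi(k)$ commute, it follows that $r\leq1_{[0,\eta]}(\pi(k))$. Hence $\sigma((k-\eta)_+)r=0$. Write $r=sr'$ with $r'\in rGr$. Lemma~\ref{lma:chart}(1) gives $(k-\eta)_+\theta(r)=\theta(\sigma((k-\eta)_+)r')=0$.
\end{proof}

\begin{thm}\label{thm:rr}
Every $C^*$-algebra $A$ satisfies $\rr(A)\leq\nd(A)$.
\end{thm}
\begin{proof}
We may assume that $A$ is unital and that $n=\nd(A)$ is finite. Let $a_0,\dots,a_n\in A$ be self-adjoint, and let $\varepsilon>0$. We have to find self-adjoint $b_j=_\varepsilon a_j$ such that $\sum_jb_j^2$ is invertible. It suffices to find them in $A_\omega$. By Lemmas \ref{lma:cover} and~\ref{lma:chart}(3), there are charts $(G_j,\sigma_j,\theta_j)$ in $A$ with $\theta_j$ injective and $\sum_ju_j\geq1/2$.

Fix $j$ and drop it from the notation. The elements $s$ and $\sigma(a)$ commute. By \ref{pgr:lin}, there is a self-adjoint unitary $y\in G$, commuting with both, such that $y\sigma(a)\geq0$. Set $b=a+\varepsilon\theta(sy)$. Then $bu=\theta(\sigma(a))+\varepsilon\theta(sy)\theta(s)$ is self-adjoint, and
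\[
b^2\geq bu^2b=(bu)^2=\theta(\sigma(a))^2+2\varepsilon\,\theta(1)^2\theta(s^2y\sigma(a))+\varepsilon^2u^4\geq\varepsilon^2u^4 .
\]
Thus $\sum_jb_j^2\geq\varepsilon^2\sum_ju_j^4$. The right side is invertible, since a state vanishing on it would vanish on $\sum_ju_j$.
\end{proof}

\section{Nuclear dimension of extensions}\label{sec:ext}

\noindent
In this section we approximate an extension without adding colours. We first fix an approximation of the quotient, and then take charts of the ideal, which are arbitrarily fine in comparison. In Lemma~\ref{lma:glue}, the part of a chart that meets the corresponding colour of the quotient is transferred to that colour. In Theorem~\ref{thm:rr0} the transfer goes the other way.

We start with a form of the lifting argument in \cite[Proposition 2.9]{WZ10}.

\begin{lma}\label{lma:lift}
Let $I\subset J$ be ideals of a unital $C^*$-algebra $A$, and let $(h_\nu)$ be an approximate unit of $I$ that is quasicentral in $A$. Let $F$ be finite-dimensional and let $\varphi\colon F\to J$ be c.p.c.\ order zero. Then there are c.p.c.\ order zero maps $\varphi_\nu\colon F\to J$ with $Q\varphi_\nu=Q\varphi$ and $\|\varphi_\nu-(1-h_\nu)\varphi\|\to0$.
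\end{lma}
\begin{proof}
Let $E$ be the $C^*$-algebra of bounded nets $(b_\nu)$ in $J$ for which $Q(b_\nu)$ is constant. Let $N\subset E$ be the ideal of nets in $I$ that tend to zero. By quasicentrality, $x\mapsto((1-h_\nu)\varphi(x))_\nu$ defines a c.p.c.\ order zero map into $E/N$. Lift it to $E$.
\end{proof}

\noindent
We will use this together with the formula $\lim_\nu\|(1-h_\nu)a\|=\|Q(a)\|$ for $a\in A$.

\begin{lma}\label{lma:glue}
Let $J$ be an ideal of a unital $C^*$-algebra $A$, let $S\subset A$ be a finite set of self-adjoint contractions, and let $0<\eta<1$. Let $F$ be finite-dimensional, $\psi\colon A\to F$ c.p.c., and $\varphi\colon F\to J$ c.p.c.\ order zero. Set $k=\varphi(1)$, and assume
\[
\varphi\psi(a)=_{\eta^3}ak\qquad(a\in S).
\]
Let $(G,\sigma,\theta)$ be a chart in $J$ with weight $u$, and let $w\in A_\omega\cap A'$ be positive with $u+w\leq1$.

Then there are finite-dimensional $F'_\lambda$, c.p.c.\ maps $\psi'_\lambda\colon A\to F'_\lambda$ and c.p.c.\ order zero maps $\varphi'_\lambda\colon F'_\lambda\to J$ whose induced maps satisfy
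\[
\varphi'\psi'(a)=_{7\eta}a(u+wk)\qquad(a\in S).
\]
If the chart is flat, then also $\varphi'(1)=_{3\eta}u+wk$.
\end{lma}
\begin{proof}
By Lemma~\ref{lma:chart}(3), it suffices to prove the estimates with $6\eta$ and $2\eta$ when $\theta$ is injective. Take $g,p,r$ from Lemma~\ref{lma:cut}, and set
\[
m=\theta(sp)+w(k-\eta)_+\in J_\omega .
\]
Then $0\leq m\leq u+w\leq1$.

For $b\in C^*(\varphi(F))$, Lemma~\ref{lma:chart}(1) and property (b) give
\[
b\theta(sp)=\theta(\sigma(b)p)=\theta(p\sigma(b))=\theta(sp)b.
\]
So $m$ commutes with $C^*(\varphi(F))$. Similarly, (c) gives $g(k)m=m$. Therefore $M(x):=m\,g(\varphi)(x)$ defines a c.p.c.\ order zero map $M\colon F\to J_\omega$ with $M(1)=m$. From $pr=0$ and (d) we get $m\theta(r)=0$, so the range of $M$ is orthogonal to $\theta(r)$.

Let $a\in S$. We have $g(t)=tg_0(t)$ for a continuous function $g_0$ bounded by $\eta^{-2}$. Multiplying the hypothesis on the right by $g_0(k)$, we obtain
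\begin{equation}\label{eq:g}
g(\varphi)(\psi(a))=_\eta ag(k),\qquad\text{and hence}\qquad M\psi(a)=_\eta am .
\end{equation}
By (c), \eqref{eq:g} and (b),
\[
(1-p)\sigma(a)p=(1-p)\sigma(ag(k))p=_\eta(1-p)\,\sigma\big(g(\varphi)(\psi(a))\big)\,p=0 .
\]
Taking adjoints gives $\|p\sigma(a)(1-p)\|\leq\eta$. Since $\sigma$ has order zero, (a) shows that $\sigma(a)(1-p-r)$ and its adjoint have norm at most $\eta$. Thus $r\sigma(a)r=_{3\eta}\sigma(a)(1-p)$, and so $\theta(r\sigma(a)r)=_{3\eta}a\theta(s(1-p))$. Adding \eqref{eq:g}, we get
\begin{equation}\label{eq:sum}
M\psi(a)+\theta(r\sigma(a)r)=_{4\eta}a\big(u+w(k-\eta)_+\big)=_\eta a(u+wk).
\end{equation}

It remains to lift. Represent $r$ by projections $r_\lambda\in G_\lambda$. Set $y_\lambda=\theta_\lambda(r_\lambda)$ and $f(t)=(1-t/\eta)_+$, and let $D_\lambda=\overline{f(y_\lambda)Jf(y_\lambda)}$. As $M(F)$ is orthogonal to $\theta(r)$, it lies in $\prod_\omega D_\lambda$. So $M$ lifts to c.p.c.\ order zero maps $M_\lambda\colon F\to D_\lambda$. Define $F'_\lambda=F\oplus r_\lambda G_\lambda r_\lambda$ and
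\[
\psi'_\lambda(a)=\psi(a)\oplus r_\lambda\sigma_\lambda(a)r_\lambda,\qquad
\varphi'_\lambda(x\oplus x')=M_\lambda(x)+(\theta_\lambda-\eta)_+(x').
\]
The algebra $D_\lambda$ is orthogonal to $(\theta_\lambda-\eta)_+(r_\lambda)=(y_\lambda-\eta)_+$. Hence $\varphi'_\lambda$ is c.p.c.\ order zero. By \eqref{eq:sum}, $\varphi'\psi'(a)=_{6\eta}a(u+wk)$.

In the flat case $s=1$, and (a) forces $r=1-p$. Then $\varphi'(1)=_\eta m+\theta(1-p)=_\eta u+wk$.
\end{proof}

\begin{prp}\label{prp:glue}
Let $I\subset J$ be ideals of a unital $C^*$-algebra $A$, and assume $\dr(J/I,A/I)\leq n$.
\begin{enumerate}[(1)]
\item If $\nd(I)\leq n$, then $\nd(J)\leq n$.
\item If $\dr(I,A)\leq n$, then $\dr(J,A)\leq n$.
\end{enumerate}
\end{prp}
\begin{proof}
Let $S\subset A$ be a finite set of self-adjoint contractions, and let $0<\eta<1$. Apply Definition~\ref{dfn:rel} in $A/I$ to $Q(S)$ and $\eta^3/2$. Lift the order zero maps to $J$, and modify the lifts by Lemma~\ref{lma:lift} with $\nu$ large. We obtain c.p.c.\ maps $\psi_i\colon A\to F_i$ and c.p.c.\ order zero maps $\varphi_i\colon F_i\to J$ such that, with $k_i=\varphi_i(1)$ and $k=\sum_ik_i$,
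\[
\varphi_i\psi_i(a)=_{\eta^3}ak_i,\qquad\|Q(k)\|\leq1,\qquad Q(kb)=_{\eta^3}Q(b)
\]
for $a\in S$ and $b\in S\cap J$.

Cover $I$ by charts with weights $u_0,\dots,u_n$, flat in case (2). Set $u=\sum_iu_i$ and $w=1-u$. Then $w$ commutes with $A$ and annihilates $I$, so $a\mapsto wa$ induces a c.p.c.\ map on $A/I$. It follows that $c:=u+wk$ is a positive contraction, and that $cb=_{\eta^3}b$ and $bc=_{\eta^3}b$ for $b\in S\cap J$.

For each $i$, apply Lemma~\ref{lma:glue} to $\psi_i$, $\varphi_i$, the $i$-th chart and $w$. The resulting maps satisfy
\[
\sum_i\varphi'_i\psi'_i(b)=_{7(n+1)\eta}bc=_{\eta^3}b\qquad(b\in S\cap J).
\]
Choosing a suitable $\lambda$ proves (1).

In case (2) we also have $\varphi'_i\psi'_i(a)=_{10\eta}a\varphi'_i(1)$ for $a\in S$, and $\sum_i\varphi'_i(1)=_{3(n+1)\eta}c$. Choose a suitable $\lambda$ and divide each $\varphi'_{i,\lambda}$ by $1+4(n+1)\eta$. This gives the conditions of Definition~\ref{dfn:rel}, with a tolerance that tends to zero with $\eta$.
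\end{proof}

\begin{thm}\label{thm:ext}
For every ideal $I$ of a $C^*$-algebra $A$,
\[
\nd(A)\leq\max\{\nd(I),\dr(A/I)\}.
\]
\end{thm}
\begin{proof}
Replacing $A$ by $A^+$ changes neither side. Now use Lemma~\ref{lma:cover}(3) for $A/I$, and Proposition~\ref{prp:glue}(1) with $J=A$.
\end{proof}

\begin{thm}\label{thm:rr0}
If $I$ is an ideal of real rank zero in a $C^*$-algebra $A$, then
\[
\nd(A)=\max\{\nd(I),\nd(A/I)\}.
\]
\end{thm}
\begin{proof}
We may assume that $A$ is unital and that the maximum $n$ is finite. By (D1) and (D2), it suffices to show $\nd(A)\leq n$. Let $S$ be a finite set of self-adjoint contractions containing $1$, and let $0<\eta<1$. Apply Lemma~\ref{lma:lift} to lifts of an $(n+1)$-coloured approximation of $A/I$. We obtain a positive contraction $h\in I$, c.p.c.\ maps $\psi_i\colon A\to F_i$ and c.p.c.\ order zero maps $\varphi_i\colon F_i\to A$ with
\begin{equation}\label{eq:split}
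h^{1/2}ah^{1/2}+\sum_i\varphi_i\psi_i(a)=_\eta a\qquad(a\in S).
\end{equation}
Cover $I$ by $n+1$ charts whose maps $\theta_\lambda$ are inclusions.

Fix a colour and drop its index. Thus $G\subset I_\omega$, $s=u$ and $\sigma(a)=ua$. Take $p,r$ from Lemma~\ref{lma:cut}, and set $q=p+r$ and $\tilde\varphi=(\varphi-\eta)_+$. For $b\in C^*(\varphi(F))$, properties (a) and (b) give $bp=\sigma(b)(up)^{-1}\in pGp$. So $p$ commutes with $C^*(\varphi(F))$. By (d), $r$ annihilates $\tilde\varphi(F)$. Therefore $q$ commutes with $\tilde\varphi(F)$.

Let $y=(uq)^{-1/2}\in qGq$, so that $qaq=y\sigma(a)y$ for all $a\in A$. Define
\[
\chi(a)=q\sigma(h^{1/2}ah^{1/2})q+y\sigma(\tilde\varphi\psi(a))y=q\big(uh^{1/2}ah^{1/2}+\tilde\varphi\psi(a)\big)q .
\]
Represent $q$ by projections $q_\lambda\in G_\lambda$. The first expression shows that $\chi$ is induced by c.p.\ maps $\chi_\lambda\colon A\to q_\lambda G_\lambda q_\lambda$. The second, together with \eqref{eq:split}, gives $\|\chi(1)\|\leq1+\eta$.

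Lift the order zero map $(1-q)\tilde\varphi$ to c.p.c.\ order zero maps $M_\lambda\colon F\to(1-q_\lambda)A(1-q_\lambda)$. The sum of $M_\lambda$ and the inclusion is a c.p.c.\ order zero map $F\oplus q_\lambda G_\lambda q_\lambda\to A$. The map $\psi\oplus(1+2\eta)^{-1}\chi_\lambda$ is c.p.c.\ for $\omega$-almost all $\lambda$. Since $\|(1-q)u\|\leq\eta$, their composition sends $a\in S$ to
\[
(1-q)\tilde\varphi\psi(a)+(1+2\eta)^{-1}\chi(a)=_{5\eta}\varphi\psi(a)+uh^{1/2}ah^{1/2}.
\]
Sum over the colours. The weights add up to an element that acts as a unit on $I$. By \eqref{eq:split}, the result is within $(5n+6)\eta$ of $a$.
\end{proof}

\section{Dimension of type I $C^*$-algebras}\label{sec:typeI}

\noindent
We now apply the results of Section~\ref{sec:ext} along a composition series. The first two lemmas deal with the successive quotients. They follow the known arguments for continuous trace algebras, compare \cite[Corollary 3.10]{KW04}.

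\begin{lma}\label{lma:ct}
Let $A$ be unital, and let $J$ be a continuous trace ideal whose spectrum $X$ satisfies $\locdim(X)\leq n$. Assume that every irreducible representation of $A$ that does not vanish on $J$ is quasidiagonal. Then $\dr(J,A)\leq n$.
\end{lma}
\begin{proof}
Each $x\in X$ determines an irreducible representation $\pi_x$ of $A$ that maps $J$ onto the compact operators. For $c\in J$, the function $x\mapsto\|\pi_x(c)\|$ is continuous and vanishes at infinity. Moreover, $C_0(X)$ acts on $J$ by central multipliers.

Let $S\subset A$ be finite and let $\varepsilon>0$. Let $K\subset X$ be the compact set where $\|\pi_x(b)\|\geq\varepsilon$ for some $b\in S\cap J$, and let $L$ be a compact neighbourhood of $K$. Then $\dim(L)\leq n$.

For $x\in L$, choose a finite-rank projection $q_x$ with $\|[q_x,\pi_x(a)]\|<\varepsilon$ for $a\in S$, and $\|(1-q_x)\pi_x(b)\|<\varepsilon$ for $b\in S\cap J$. Set $F_x=q_x\pi_x(J)q_x$ and $\psi_x=q_x\pi_x(\cdot)q_x$. Lift the inclusion $F_x\subset\pi_x(J)$ to a c.p.c.\ order zero map $\varphi_x\colon F_x\to J$. The elements
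\[
\varphi_x\psi_x(a)-a\varphi_x(1)\quad(a\in S),\qquad\varphi_x(1)b-b\quad(b\in S\cap J)
\]
of $J$ have norm less than $\varepsilon$ at $x$, and hence on an open neighbourhood $U_x$.

The cover $(U_x)$ of $L$ has a finite open refinement that splits into $n+1$ families of pairwise disjoint sets, see \cite[Section 1]{KW04}. Take a subordinate partition of unity, and multiply it by a cutoff that is $1$ on $K$ and is supported in the interior of $L$. This gives finitely many positive functions $f_\beta\in C_0(X)$, each with a colour in $\{0,\dots,n\}$, such that:
\begin{itemize}
\item $f_\beta$ vanishes outside some $U_{x(\beta)}$;
\item distinct functions of the same colour are orthogonal;
\item $\sum_\beta f_\beta\leq1$, with equality on $K$.
\end{itemize}
Summing over the indices $\beta$ of colour $i$, define
\[
F_i=\bigoplus F_{x(\beta)},\qquad\psi_i=\bigoplus\psi_{x(\beta)},\qquad\varphi_i=\sum f_\beta\varphi_{x(\beta)} .
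\]
Then $\varphi_i$ is c.p.c.\ order zero, $\|k\|\leq1$, and condition (i) of Definition~\ref{dfn:rel} holds. For $b\in S\cap J$ we have
\[
kb-b=\sum_\beta f_\beta\big(\varphi_{x(\beta)}(1)b-b\big)-\Big(1-\sum_\beta f_\beta\Big)b .
\]
At every point of $X$, this is a convex combination of operators of norm at most $\varepsilon$. This proves (ii).
\end{proof}

\begin{lma}\label{lma:lower}
If $A$ is of type I, then $\topdim(A)\leq\nd(A)$.
\end{lma}
\begin{proof}
By \ref{pgr:topdim}, (D1) and (D2), we may assume that $A$ has continuous trace. By Fell's condition, every point of the spectrum has a compact neighbourhood $Y$ such that $C(Y)$ is a corner of a quotient of $A$. Using \cite[Proposition 1.1]{BP91} and Theorem~\ref{thm:rr}, we get $\dim(Y)=\rr(C(Y))\leq\nd(C(Y))\leq\nd(A)$.
\end{proof}

\begin{prp}\label{prp:nd}
Let $I$ be an ideal of $A$ such that $A/I$ is of type I. Then
\[
\nd(A)=\max\{\nd(I),\topdim(A/I)\}.
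\]
\end{prp}
\begin{proof}
Let $n$ be the maximum. Lemma~\ref{lma:lower} gives $n\leq\nd(A)$, and for the converse we may assume $n<\infty$. Pull back a composition series of $A/I$ as in \ref{pgr:topdim} to ideals $J_\alpha$ with $J_0=I$ and $J_\mu=A$.

Let $C=J_{\alpha+1}/J_\alpha$. Irreducible representations of $C^+$ take values in the compact operators plus scalars, so they are quasidiagonal. Lemma~\ref{lma:ct} gives $\dr(C,C^+)\leq n$, and hence $\dr(C)\leq n$. Now $\nd(J_\alpha)\leq n$ follows by transfinite induction, using Theorem~\ref{thm:ext} at successor ordinals and (D5) at limit ordinals.
\end{proof}

\begin{prp}\label{prp:dr}
Let $I$ be a type I ideal of $A$. Assume that every irreducible representation of $A$ that does not vanish on $I$ is quasidiagonal. Then
\[
\dr(A)=\max\{\topdim(I),\dr(A/I)\}.
\]
\end{prp}
\begin{proof}
Let $n$ be the maximum. Lemma~\ref{lma:lower} gives $n\leq\dr(A)$. For the converse we may assume that $n<\infty$ and, after passing to $A^+$, that $A$ is unital. Let $(J_\alpha)$ be a composition series of $I$ as in \ref{pgr:topdim}. We show $\dr(J_\alpha,A)\leq n$ by transfinite induction.

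This is trivial for $J_0=0$. Lemma~\ref{lma:ct} gives $\dr(J_{\alpha+1}/J_\alpha,A/J_\alpha)\leq n$, so Proposition~\ref{prp:glue}(2) provides the successor step. At a limit ordinal $\alpha$, approximate the elements of $S\cap J_\alpha$ by elements of some $J_\gamma$ with $\gamma<\alpha$, and add these to $S$. The maps for $J_\gamma$ then also serve for $J_\alpha$, because $\|k\|\leq1$.

Thus $\dr(I,A)\leq n$. Lemma~\ref{lma:cover}(3) and Proposition~\ref{prp:glue}(2) now give $\dr(A,A)\leq n$.
\end{proof}

\noindent
We have reached the main result.

\begin{thm}\label{thm:main}
Let $A$ be a type I $C^*$-algebra. Then
\[
\nd(A)=\topdim(A).
\]
If every irreducible representation of $A$ is quasidiagonal, then also $\dr(A)=\topdim(A)$. Otherwise $\dr(A)=\infty$.
\end{thm}
\begin{proof}
Apply Proposition~\ref{prp:nd} with $I=0$, Proposition~\ref{prp:dr} with $I=A$, and \ref{pgr:qd}.
\end{proof}

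\begin{cor}
\begin{enumerate}[(1)]
\item Formula \eqref{eq:max} holds whenever $A/I$ is of type I.
\item Every CCR algebra satisfies $\dr(A)=\nd(A)=\topdim(A)$.
\item Every type I $C^*$-algebra satisfies $\rr(A)\leq\topdim(A)$.
\end{enumerate}
\end{cor}
\begin{proof}
For (1), combine Theorem~\ref{thm:main} with Proposition~\ref{prp:nd}. For (2), note that representations by compact operators are quasidiagonal. For (3), use Theorem~\ref{thm:rr}.
\end{proof}

\begin{rmk}
Subalgebras of type I algebras are of type I. So Theorem~\ref{thm:main} transfers (D1)--(D6) from the nuclear dimension to the topological dimension, which is the main theorem of \cite{Thi13}. By (D5), it also shows that Thiel's extension of $\topdim$ to all $C^*$-algebras dominates $\nd$.

The estimate in (3) is attained by commutative algebras. For CCR algebras it follows from the work of Brown, \cite{Bro16}, who also treats certain extensions. The Toeplitz algebra, with $\topdim=1$ and $\dr=\infty$, shows that the second case of Theorem~\ref{thm:main} occurs.
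\end{rmk}

\section{Graph $C^*$-algebras}\label{sec:graph}

\noindent
The $C^*$-algebra of a finite graph is an iterated extension of type I algebras and Kirchberg algebras. Proposition~\ref{prp:nd} handles the type I quotients, and we now treat the Kirchberg quotients. In this section $\omega$ is a free ultrafilter on $\mathbb N$.

An extension is \emph{full} if its Busby map sends nonzero elements to full elements of the corona algebra. We use the following result, which is based on Szab\'o's $KK$-uniqueness theorem.

\begin{thm}[{\cite[Theorem D]{EFS26}}]\label{thm:EFS}
Let $0\to I\to A\to B\to0$ be a full extension of separable $C^*$-algebras, with $I$ stable and of finite nuclear dimension. Let $D$ be separable and nuclear. Let $\psi\colon D\to B_\omega$ be a c.p.c.\ order zero map whose associated ${}^*$-homomorphism $C_0((0,1])\otimes D\to B_\omega$ is injective. Then any two c.p.c.\ order zero lifts $D\to A_\omega$ of $\psi$ are unitarily equivalent.
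\end{thm}

\noindent
In the next proof, colour $1$ is treated as in \cite{EFS26}. The additional step is a rotation in colour $0$, in the spirit of Berg's technique, \cite{Ber74}.

\begin{prp}\label{prp:kirch}
Let $A$ be separable and unital, and let $I$ be an ideal such that $B=A/I$ is a Kirchberg algebra. Let $P\in A$ be a projection with $1-P\in I$. Assume that $PIP$ is stable, and that every element of $PAP\setminus I$ is full in $PAP$. Then $\nd(A)\leq\max\{\nd(I),1\}$.
\end{prp}
\begin{proof}
We have $\nd(B)=1$ by \cite[Theorem G]{BBSTWW}. If $PIP=0$, then $A\cong I\oplus B$ and we are done. So assume that $PIP\neq0$ and that $n=\max\{\nd(I),1\}$ is finite. Write $C=A_\omega\cap A'$.

\emph{Step 1: The charts of $B$.} Cover $B$ by two charts, with weights $\bar v_0+\bar v_1=1$. We claim that both weights have spectrum $[0,1]$.

Otherwise there is $\gamma\in(0,1)$ outside the spectrum of $\bar v_0$. The projections $1_{(\gamma,1]}(\bar v_0)$ and $1_{(1-\gamma,1]}(\bar v_1)$ then add up to $1$. Let $R$ be a nonzero one of them, belonging to the chart $(G,\sigma,\theta)$. Then $b\mapsto Rb$ embeds $B$ into $C^*(\theta(G))$, which is a quotient of $C_0((0,1])\otimes G$. Composing with a suitable irreducible representation, we embed $B$ into a quotient of $G$. This is impossible, since $G$ has stable rank one and $B$ contains an infinite projection.

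As $B$ is simple, the claim shows that both maps $b\mapsto\bar v_ib$ satisfy the injectivity hypothesis of Theorem~\ref{thm:EFS}.

\emph{Step 2: A partition of unity.} Cover $I$ by charts with weights $u_0,\dots,u_n$, and set $u=\sum_ju_j$. Using a quasicentral approximate unit, choose a positive contraction $g_1\in I_\omega\cap C$ with $g_1u=u$.

For each $\lambda\in\mathbb N$, lift the order zero maps of the two charts of $B$ to $A$, and apply Lemma~\ref{lma:lift} with $\nu=\nu(\lambda)$ sufficiently large. Then $g_2=(h_{\nu(\lambda)})_\lambda\in I_\omega\cap C$ satisfies $g_2g_1=g_1$, and the two lifted compositions add up to $a\mapsto(1-g_2)a$. By \ref{pgr:rn}, we obtain two charts in $A$ whose weights $v_i$ lift $\bar v_i$ and satisfy $v_0+v_1=1-g_2$. Set $y=g_1-u$ and
\[
w_0=(u_0+y)+v_0,\qquad w_1=u_1+(g_2-g_1+v_1),\qquad w_j=u_j\quad(j\geq2).
\]
These are positive elements of $C$ with sum $1$. Both $w_0$ and $w_1$ are displayed as sums of two orthogonal terms.

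There is a positive contraction $h\in I_\omega\cap C$ that commutes with $u_0$, acts as a unit on $I$, and satisfies $uh=h$. Indeed, constant sequences from a quasicentral approximate unit satisfy these relations approximately, so the $\varepsilon$-test, \cite[Lemma 3.1]{KR14}, applies. Set
\[
f=(2h-1)_+,\qquad e=\min\{2h,1\},\qquad x=fu_0,\qquad z=(1-f)u_0.
\]
Then $ex=x$, $ey=0$ and $[e,z]=0$. Both $y$ and $z$ lie in $I_\omega$ and annihilate $I$.

\emph{Step 3: Two rules.} For positive contractions $c,c'$ in matrix algebras over $C$, write $c\sim c'$ if the maps $a\mapsto ca$ and $a\mapsto c'a$, padded with zeros, are approximately unitarily equivalent in some $M_l(A_\omega)$. This is an equivalence relation that is compatible with direct sums.

The unitary
\[
U=\begin{pmatrix}e&-(1-e^2)^{1/2}\\(1-e^2)^{1/2}&e\end{pmatrix}\in M_2(C)
\]
commutes with $z\oplus z$ and $x\oplus0$, and it conjugates $y\oplus0$ to $0\oplus y$. Hence
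\begin{equation}\label{eq:swap}
(z+x+y)\oplus z\sim(z+x)\oplus(z+y).
\end{equation}
The same rotation shows that $c+c'\sim c\oplus c'$ for orthogonal positive contractions $c,c'\in C$. Here one approximates $c$ by $(c-\varepsilon)_+$, and replaces $e$ by $\min\{c/\varepsilon,1\}$.

The second rule concerns positive contractions $c\in M_l(C)$:
\begin{equation}\label{eq:absorb}
\text{if $cI=0$ and $c\equiv v_i\oplus0$ modulo $M_l(I_\omega)$, then $c\sim v_i$.}
\end{equation}
To see this, note that $a\mapsto ca$ induces an order zero map on $B$. It takes values in $M_l(PAP)_\omega$, because $1-P\in I$. The same holds for $v_i\oplus0$, and both maps lift $b\mapsto\bar v_ib\oplus0$. By hypothesis, $M_l(PAP)$ is a full extension of $M_l(B)$ by the stable ideal $M_l(PIP)$, which has finite nuclear dimension. So Theorem~\ref{thm:EFS} gives \eqref{eq:absorb}.

\emph{Step 4: Conclusion.} By \eqref{eq:absorb}, $w_1\sim u_1\oplus(g_2-g_1+v_1)\sim u_1\oplus v_1$. Since $u_0=z+x$, rules \eqref{eq:absorb}, \eqref{eq:swap} and again \eqref{eq:absorb} give
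\[
w_0\sim(u_0+y)\oplus v_0\sim(u_0+y)\oplus z\oplus v_0\sim u_0\oplus(z+y)\oplus v_0\sim u_0\oplus v_0 .
\]
Each $u_j$ and $v_i$ is the weight of a chart. Direct sums and unitary conjugates of c.p.c.\ order zero maps are again of this kind, and unitaries lift from ultrapowers. Therefore, for some $l$, the corner embedding $A\to M_l(A)$ has arbitrarily good $(n+1)$-coloured approximations, with order zero maps into $M_l(A)$.

Since the corner is hereditary, the order zero maps can be moved into $A$. This is the argument of \cite[Proposition 2.5]{WZ10}, which only uses approximations for elements of the hereditary subalgebra; see also \cite[Proposition 1.6]{BGSW22}. Thus $\nd(A)\leq n$.
\end{proof}

\begin{thm}
Every directed graph $E$ satisfies $\nd(C^*(E))\leq1$.
\end{thm}
\begin{proof}
Every graph algebra is Morita equivalent to an inductive limit of $C^*$-algebras of finite graphs, see \cite[Section 1]{RS04}. So we may assume that $E$ is finite, and we use induction on the number of vertices. We follow the conventions of \cite{BPRS00}, so that $s_\alpha^*s_\alpha=p_{r(\alpha)}$. Write $A=C^*(E)$.

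Choose a strongly connected component $V$ that cannot be reached from any vertex outside $V$. The set $H=E^0\setminus V$ is hereditary. It generates the ideal
\[
I=\overline{\operatorname{span}}\{s_\alpha s_\beta^*: r(\alpha)=r(\beta)\in H\},
\]
which is Morita equivalent to the algebra of the subgraph on $H$, see \cite[Section 4]{BPRS00}. By induction, $\nd(I)\leq1$.

If $V$ is a single vertex without a loop, then $A/I$ is $0$ or $\mathbb C$. Otherwise $H$ is saturated, and $A/I$ is the algebra of the subgraph on $V$. This is $M_k(C(\mathbb T))$ if that subgraph is a single cycle, and a unital Kirchberg algebra if it is not. In the type I cases, Proposition~\ref{prp:nd} gives $\nd(A)\leq1$.

In the Kirchberg case, we verify the hypotheses of Proposition~\ref{prp:kirch} for $P=\sum_{v\in V}p_v$. Let $q_m=\sum s_\alpha s_\alpha^*$, summed over the paths of length $m$ inside $V$. Then $q_m\leq P$ and $1-q_m\in I$. Also, $q_ms_\alpha=0$ whenever $r(\alpha)\in H$ and $|\alpha|\leq m$. So $(1-q_m)$ is an approximate unit of $I$.

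For each $v\in V$, choose a path $\alpha_v$ of length $m$ inside $V$ with range $v$. Then $t_m=\sum_vs_{\alpha_v}\in PAP$ satisfies $t_m^*t_m=P$ and $t_mt_m^*\leq q_m$. Thus each projection $P-q_m$ of the approximate unit of $PIP$ is equivalent to the orthogonal projection $t_m(P-q_m)t_m^*$. Hence $PIP$ is stable, by \cite[Section 2]{HR98}.

Finally, let $K$ be an ideal of $A$ that is not contained in $I$. Since $A/I$ is simple, $I$ maps onto the unital algebra $A/K$. So the projections $1-q_m$ converge to $1$ modulo $K$, and $q_m\in K$ for large $m$. Then $P=t_m^*q_mt_m\in K$. This shows that every element of $PAP\setminus I$ is full in $PAP$.
\end{proof}

\begin{rmk}\label{rmk:open}
Formula \eqref{eq:max} remains open for arbitrary extensions. Lemma~\ref{lma:glue} needs $\varphi\psi(a)$ to be close to $a\varphi(1)$, which the decomposition rank provides and the nuclear dimension in general does not. Theorem~\ref{thm:rr0} needs projections in the ideal, and Proposition~\ref{prp:kirch} needs absorption. Our arguments do not apply when all three are missing.
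\end{rmk}

\end{document}
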